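\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\inprod}[1]{\langle #1\rangle}
\newcommand{\KL}[2]{\mathrm{KL}\big(#1\,\big\|\,#2\big)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{The space complexity of continuously monitoring the $\ell_2$ norm,\\ with or without an adaptive adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An insertion-only stream $a_1,\ldots,a_m\in[n]$ has a frequency vector $x^{(t)}$ at each time $t$. A strong tracking algorithm must report a $(1\pm\eps)$-approximation to the norm of $x^{(t)}$ at all times, with total failure probability at most $\delta$. We show that for the $\ell_2$ norm the space complexity of this problem is
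$$\Theta\big(\eps^{-2}\log n\cdot(\log\log m+\log(1/\delta))\big)\ \text{ bits},$$
whenever $n\le m\le 2^n$, $\eps$ is below an absolute constant, and $\eps^{-1}(\log\log m+\log(1/\delta))\le n^{1/2-\Omega(1)}$. The lower bound holds for all algorithms, on streams fixed in advance. Thus the $\log\log m$ factor in the known trackers is necessary, and monitoring is strictly harder than answering one query. The upper bound holds even if each update is chosen by an adversary who has seen all earlier estimates. Thus adversarial robustness costs only a constant factor for this problem, where previous algorithms lost polylogarithmic factors. The same robust upper bound holds for $\ell_p$ for every $0<p\le2$.
\end{abstract}

\section{Introduction}

A stream of indices $a_1,\ldots,a_m\in[n]$ defines the vectors $x^{(t)}\in\bR^n$, where $x^{(t)}_i$ counts the occurrences of $i$ among the first $t$ indices. Alon, Matias and Szegedy \cite{AMS99} showed that $\Oh(\eps^{-2})$ words of memory suffice to estimate $\|x^{(m)}\|_2$ within a factor $1\pm\eps$ with constant probability. This was extended to all $0<p\le 2$ in \cite{Ind06,KNW10}. For $p=2$ a matching lower bound in insertion-only streams is recent. Braverman and Zamir \cite{BZ25} proved that $\Omega(\eps^{-2}\log(\eps^2n))$ bits are needed, and Swartworth, Woodruff and Zhou \cite{SWZ26} proved the bound $\Omega(\eps^{-2}\log(1/\delta)\log(\eps\sqrt n/\log(1/\delta)))$ for failure probability $\delta$.

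Those results concern one query at the end of the stream. A monitoring system reports an estimate after every update, and all of its estimates should be correct. Its estimates may also influence the data that arrives later, as when traffic is rerouted after an alarm. The following definition covers both requirements.

\begin{definition}
An algorithm that outputs $\tilde f_t$ after the $t$-th update provides {\em\textbf{strong tracking}} of $f$ with accuracy $\eps$ and failure probability $\delta$ if, for every fixed stream,
$$\Pr\big(\exists t\in[m]:\ |\tilde f_t-f(x^{(t)})|>\eps f(x^{(t)})\big)\le\delta .$$
It provides {\em\textbf{robust tracking}} if the same holds whenever each $a_t$ is chosen by a computationally unbounded adversary who has seen $\tilde f_1,\ldots,\tilde f_{t-1}$.
\end{definition}

For constant $\delta$, a union bound over all times gives strong tracking of $\|x\|_p$ in $\Oh(\eps^{-2}\log m)$ words. Following \cite{HTY14,BCIW16}, the bound for $p=2$ was reduced to $\Oh(\eps^{-2}\log\log m)$ words in \cite{BCI17}. B{\l}asiok, Ding and Nelson \cite{BDN17} obtained $\Oh(\eps^{-2}(\log\log m+\log(1/\eps)))$ words for all $0<p\le2$. They also pointed out that no overhead at all was known to be necessary for continuous monitoring. The $\log\log m$ comes from a union bound over the times at which the norm doubles. B{\l}asiok \cite{Bla18} later showed that an analogous term is needed for counting distinct elements. For $\ell_2$, to our knowledge, it has been shown necessary only for restricted algorithms, namely linear sketches \cite{HTY14}.

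Robust tracking was first studied systematically by Ben-Eliezer, Jayaram, Woodruff and Yogev \cite{BJWY22}, who ran about $1/\eps$ copies of the tracker of \cite{BDN17}. Hassidim et al.\ \cite{HKM20} used differential privacy to reduce the overhead to $\eps^{-1/2}$ times logarithmic factors. Woodruff and Zhou \cite{WZ21} introduced difference estimators and obtained $\eps^{-2}\log n\cdot\poly(\log(1/\eps),\log\log n)$ bits for $m=\poly(n)$. Attias et al.\ \cite{ACSS23} combined the last two methods, and Gribelyuk et al.\ \cite{GLL26} recently obtained $\eps^{-2}\poly(\log n)$ bits for $p=2$ even with deletions. These bounds leave open whether robustness has any asymptotic cost.

\paragraph{Our contribution.} We determine the cost of monitoring and the cost of robustness for the $\ell_2$ norm, up to constant factors. Write
$$\Lambda=\log\log m+\log(1/\delta).$$
We show that every strong tracking algorithm for $\|x\|_2$ uses $\Omega(\eps^{-2}\Lambda\log n)$ bits in the range of parameters given in the abstract (Theorem~\ref{thm:lower}). We also give a robust tracking algorithm for $\|x\|_p$, for every $0<p\le 2$, that uses $\Oh(\eps^{-2}\Lambda\log n)$ bits (Theorem~\ref{thm:upper}). It needs no random oracle and no cryptographic assumption. In particular, for $m=n^{\Theta(1)}$ with $m\ge n$, and constant $\delta$, one $\ell_2$ query costs $\Theta(\eps^{-2}\log n)$ bits, while strong tracking and robust tracking each cost
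$$\Theta(\eps^{-2}\log n\log\log n)\ \text{ bits}.$$

For $p<2$ our algorithm removes the $\log(1/\eps)$ term from the strong tracking bound of \cite{BDN17}, although it gives a stronger guarantee. For all $p\le 2$ it also replaces the word size $\log(nm)$ by $\log n$. We do not claim optimality for $p<2$. Indeed, for $p<1$ a single query is known to need fewer bits \cite{JW19}, and Corollary~\ref{cor:small} gives a similar saving for robust tracking.

\section{Notation}

Logarithms are base $2$, and $m\ge4$, $\delta\le1/3$. The exponent $p\in(0,2]$ is fixed, and constants may depend on it. We write $u\preceq v$ if $u_i\le v_i$ for all $i$. We set $x^{(0)}=0$, and we let $x[a,b]=x^{(b)}-x^{(a)}$ if $a\le b$ and $x[a,b]=0$ otherwise. Put $\rho=\min(p,1)$ and $\kappa=\max(p,1)$. Then
\begin{equation}\label{eq:norm}
\|u+v\|_p^\rho\le\|u\|_p^\rho+\|v\|_p^\rho\ \text{ for all }u,v,\qquad
\|u+v\|_p^\kappa\ge\|u\|_p^\kappa+\|v\|_p^\kappa\ \text{ for }u,v\succeq0 .
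\end{equation}
For $p<1$ the second statement is the reverse Minkowski inequality.

Algorithms know $n,m,\eps,\delta$. Our algorithm may toss fresh coins, but it pays for every random bit it stores. Our lower bound allows a free random string, and arbitrary transition and output functions that may depend on the time. We use $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy.

\section{Preliminaries}

We use the strong tracking theorem of B{\l}asiok, Ding and Nelson only with constant accuracy.

\begin{theorem}[{\cite[Section 5.2]{BDN17}}]\label{thm:bdn}
For $p\in(0,2]$, strong tracking of $\|x\|_p$ with accuracy $1/5$ and failure probability $\delta'$ is possible in $\Oh(\log(nm)(\log\log m+\log(1/\delta')))$ bits.
\end{theorem}

For $1\le p\le2$ let $Z^*$ be the symmetric stable variable with $\E\exp(\mathbf{i}uZ^*)=\exp(-|u|^p)$. For $p<1$ let $Z^*$ be the positive stable variable with $\E\exp(-uZ^*)=\exp(-u^p)$ for $u\ge0$. Both are elementary functions of a uniform point of the unit square \cite{CMS76}. These functions and their gradients are at most $\poly(M)$ at distance $1/M$ from the boundary. Rounding the uniform point therefore gives the following standard fact (see \cite{Ind06,KNW10}).

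\begin{lemma}\label{lem:round}
For $M\ge2$ one can compute, from $\Oh(\log M)$ random bits and in $\Oh(\log M)$ space, a fixed-point number of $\Oh(\log M)$ bits that can be coupled to lie within $1/M$ of $Z^*$ with probability $1-1/M$. It is nonnegative if $p<1$.
\end{lemma}

We also need two facts about relative entropy.

\begin{lemma}\label{lem:kl}
Let $P,Q$ be distributions on a finite set. Then $\KL{P}{Q}\ge P(A)\log(1/Q(A))-1$ for every event $A$, and $\KL{P}{\frac{P+Q}2}\le\KL{Q}{P}$.
\end{lemma}
\begin{proof}
The first claim is data processing applied to the indicator of $A$. For the second, measure in nats. Relative entropy is at most the $\chi^2$ divergence and at least the squared Hellinger distance, so
$$\KL{P}{\tfrac{P+Q}2}\le\sum_\omega\frac{(P_\omega-Q_\omega)^2}{2(P_\omega+Q_\omega)}\le\sum_\omega\big(\sqrt{P_\omega}-\sqrt{Q_\omega}\big)^2\le\KL{Q}{P}.\qedhere$$
\end{proof}

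\section{Overview of approach}

Consider a part of the stream in which the norm is about $1$. As in \cite{WZ21}, we cut it into nested blocks, and we write the current value as a telescoping sum with $\Oh(1)$ blocks from each level. If the updates in a block have $p$-th moment $\gamma$, then one sketch counter estimates the change across that block with variance $\Oh(\gamma)$. So $\gamma/\eps^2$ counters suffice for one block. For $p\ge1$ there are up to $1/\gamma$ such blocks. If each receives a fresh sketch, then every level costs $1/\eps^2$. Adding the costs and the errors of $\log(1/\eps)$ levels then loses powers of $\log(1/\eps)$.

We use a single sketch for all the blocks of a level, and we protect it with noise. The estimates for these blocks have {\em total} variance $\Oh(1)$. We show that in this situation about $\sqrt\gamma/\eps^2$ counters suffice for the whole level, even when the blocks are chosen adaptively. Both the costs and the errors can then be made to decrease geometrically with the level. Protecting difference estimators with noise was proposed in \cite{ACSS23}. What we need in addition is a bound in terms of total variance, with no factor of $\log(1/\eps)$ or $\log m$ in its main term and with linear dependence on $\log(1/\delta)$.

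Two other sources of logarithms remain. First, the times at which blocks end can leak information. We choose these times with separate, disposable trackers of constant accuracy, which look only at the updates in the current block. Second, a sketch that must be accurate now has to be started about $\log(1/\eps)$ doublings earlier, so many sketches are alive at once. We therefore also telescope over the starting point, in the manner of multi-index Monte Carlo \cite{HNT16}. The correction for data that is $j$ doublings old has variance $\Oh(2^{-pj})$, so the long-lived sketches are small.

For the lower bound we concatenate about $\log m$ independent instances with geometrically increasing weights. A tracker must solve one of them with error probability $\Oh(\delta/\log m)$. This kind of reduction was used for distinct elements in \cite{Bla18}. The worst-case statement of \cite{SWZ26} is not enough for it: the weights can grow by only a constant factor, so we need a hard {\em distribution} whose second moment has a fixed order of magnitude. We prove such a distributional bound directly. The instances follow \cite{BZ25,SWZ26}, and the addition of information across scales goes back to \cite{BGW20,BZ25}.

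\section{Analysis}

We begin with two lemmas on adaptive estimation and one on the sketch. An {\em analyst} asks at most $k$ queries $q_1,q_2,\ldots$, each a real function on a fixed finite probability space, and each chosen after the earlier answers are seen. A {\em mechanism} holds hidden samples from this space and answers the queries. We write $\mu(q)$ and $\Var(q)$ for the mean and variance of $q$ at a fresh sample. Assumptions on the queries must hold for every possible sequence of answers. The analyst's coins are independent of the mechanism's, so we may take the analyst to be deterministic.

The mechanism in the first lemma is essentially that of Blanc \cite{Blanc23}, and so is the boosting step, which builds on \cite{Sha03}. To get a bound in terms of total variance, we analyze it with a leave-one-out comparison (cf.\ \cite{FS18}) and a soft selection of the worst query (cf.\ \cite{BNS16}).

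\begin{lemma}\label{lem:coarse}
Suppose the queries take values in $[0,1]$ and $\sum_t\Var(q_t)\le V$. There is a mechanism with $\Oh((\sqrt V+\log 2k)\log(2k/\delta))$ independent samples that, with probability at least $1-\delta$, answers every $q_t$ within $1/100$ of $\mu(q_t)$.
\end{lemma}
\begin{proof}
Take $G$ batches of $r$ samples each. Let $q(S)$ be the average of $q$ over a batch $S$. On query $q$, each batch $S$ releases a random bit that equals $1$ with probability $\frac14+\frac12q(S)$. The answer is twice the average bit, minus $\frac12$. Put $\tau=1/300$ and $\gamma=4^{-1/\tau}$. Call a batch {\em spoiled} if $|q_t(S)-\mu(q_t)|>\tau$ for some $t$.

\emph{One batch.} Let an analyst obeying the assumptions interact directly with one batch $S=(\omega_1,\ldots,\omega_r)$. We claim that $S$ is spoiled with probability at most $\gamma$ if $r\ge C(\sqrt V+\log 2k)$ for a large constant $C$. Pad with constant queries so that there are exactly $k$, and write $\xi_t=q_t-\mu(q_t)$.

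Define {\em experiment $i$} by using $\mu(q_t)$ in place of $q_t(\omega_i)$ whenever a bit is generated. In experiment $i$, the sample $\omega_i$ is independent of the pair consisting of the transcript and the other samples. Given the samples and the past, the bias of the $t$-th bit lies in $[\frac14,\frac34]$ both in experiment $i$ and in the real experiment, and the two biases differ by $|\xi_t(\omega_i)|/(2r)$. By the chain rule, the joint laws of the samples and the transcript satisfy
$$\KL{\text{experiment }i}{\text{real}}\le\Oh(r^{-2})\E_{\text{experiment }i}\sum_t\xi_t(\omega_i)^2\le\Oh(V/r^2).$$
By Pinsker's inequality, these laws are at total variation distance $\Oh(\sqrt V/r)$.

Let $f_1,\ldots,f_{2k}$ list the functions $\pm\xi_t$. For $0<\lambda\le1$ let $\pi$ be the distribution on $[2k]$ with $\pi_s\propto\exp(\lambda\sum_if_s(\omega_i))$. Define $\pi^i$ in the same way with $\omega_i$ omitted, so that $\|\pi-\pi^i\|_1=\Oh(\lambda)$. The entropy of $\pi$ is at most $\ln 2k$ nats, and hence
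$$\max_s\sum_if_s(\omega_i)\le\frac1\lambda\ln\sum_s\exp\Big(\lambda\sum_if_s(\omega_i)\Big)\le\frac{\ln 2k}\lambda+\sum_i\sum_s\pi_sf_s(\omega_i).$$
The variable $\sum_s\pi^i_sf_s(\omega_i)$ lies in $[-1,1]$ and has mean zero in experiment $i$. Its real mean is therefore $\Oh(\sqrt V/r)$. It follows that
$$\E\max_t|\xi_t(S)|\le\frac{\ln 2k}{\lambda r}+\Oh(\lambda)+\Oh(\sqrt V/r).$$
This is at most $\tau\gamma$ if $\lambda$ is a small constant and $C$ is large. Markov's inequality proves the claim.

\emph{Many batches.} The {\em history} $h$ of a batch is the list of the queries it has answered and the bits it has released. The likelihood of the full transcript factors over the batches. So, given the transcript, the batches are independent, and the law of each depends only on its own history. Let $U(h)$ be the supremum, over all strategies for continuing from $h$ within the assumptions, of the conditional probability that the batch ends up spoiled. The claim gives $U(\emptyset)\le\gamma$.

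Reveal the bits one at a time. Each bit changes one history, and by the definition of $U$ it does not increase the corresponding value of $U$ in conditional expectation. Thus, for any set $T$ of batches, $\prod_{g\in T}U(h_g)$ is a supermartingale. Its final value is at least the conditional probability that all batches in $T$ are spoiled. That event therefore has probability at most $\gamma^{|T|}$. The probability that $\tau G$ or more batches are spoiled is at most $2^G\gamma^{\tau G}=2^{-G}$.

If fewer are spoiled, then for each $t$ the average of $q_t(S)$ over the batches is within $2\tau$ of $\mu(q_t)$. By Hoeffding's inequality, conditionally on the samples and the past, the $t$-th answer is within $\tau$ of that average except with probability $2\exp(-\Omega(G))$. Taking $G=\Oh(\log(2k/\delta))$ finishes the proof.
\end{proof}

The next lemma reaches high accuracy by averaging samples in groups, as in \cite{FS17}, and repeatedly halving an interval that contains the mean.

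\begin{lemma}\label{lem:fine}
Suppose $|\mu(q_t)|\le4$, $\Var(q_t)\le v$ and $\sum_t\Var(q_t)\le B$. Let $0<\eta\le1/2$ and $D=(\sqrt{B/v}+\log2k)\log(2k/\delta)$. There is a mechanism that, with probability at least $1-\delta$, answers every query within $\eta$, and that uses
$$\Oh\big(D\,(v/\eta^2+\log^2(1/\eta))\big)$$
samples. The samples form $\Oh(D\log^2(1/\eta))$ independent groups, and within a group they need only be pairwise independent.
\end{lemma}
\begin{proof}
Let $\eta_i=2^i\eta$, and let $i_0$ be least with $\eta_{i_0}\ge2$. A query $q$ passes through stages $i=i_0,\ldots,0$. Stage $i$ receives a number $c$ with $|c-\mu(q)|\le2\eta_i$, initially $c=0$, and returns a number within $\eta_i$ of $\mu(q)$.

Stage $i$ has its own copy of the mechanism of Lemma~\ref{lem:coarse}, with failure probability $\delta/2^{i+1}$. One sample of that mechanism is a group of $s_i=\lceil100v/\eta_i^2\rceil$ pairwise independent samples. Let $\bar q$ be the average of $q$ over a group, and let $\hat q$ be $\bar q$ clipped to $[c-2\eta_i,c+2\eta_i]$. The stage asks the $[0,1]$-valued query $(\hat q-c+2\eta_i)/(4\eta_i)$ and inverts this affine map on the answer.

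Clipping is $1$-Lipschitz, so it does not increase variance. Whatever $c$ is, the new query has variance at most $\Var(q)/(16s_i\eta_i^2)\le\Var(q)/v$. So Lemma~\ref{lem:coarse} applies with $V=B/v$, where the other stages count as part of the analyst. Suppose that all stages succeed. By induction $\mu(q)$ lies in the clipping interval, so $|\hat q-\mu(q)|\le|\bar q-\mu(q)|$ and $|\mu(\hat q)-\mu(q)|\le\sqrt{v/s_i}\le\eta_i/10$. The error of stage $i$ is then at most $\eta_i/10+4\eta_i/100\le\eta_i$.

Stage $i$ uses $\Oh((i+1)D)$ groups of size $\Oh(1+4^{-i}v/\eta^2)$. Summing over $i$ gives both bounds.
\end{proof}

Apart from the ability to evaluate the current query at each sample, these mechanisms need only $\Oh(1)$ working registers. We round $\eta$ down and all sample sizes up to powers of two, so that fixed-point queries lead to exact fixed-point arithmetic.

Let $g(u)=\cos u$ if $p\ge1$, and let $g(u)=\exp(-u)$ if $p<1$. The cosine estimator and its analysis under bounded independence are due to \cite{KNW10}. We include a proof that covers both choices of $g$, by a truncation argument of the kind used in \cite{GKM18}.

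\begin{lemma}\label{lem:feature}
Fix a constant $C_0$, and let $0<\zeta\le1/2$. There is a random vector $Z\in\bR^n$, generated from a uniform seed of $\Oh(\log(1/\zeta)\log(n/\zeta))$ bits, whose entries are fixed-point numbers of $\Oh(\log(n/\zeta))$ bits and are nonnegative if $p<1$, with the following property. For all $0\preceq y\preceq y'$ with $\|y'\|_p\le C_0$,
\begin{align}
\big|\E g(\inprod{Z,y})-\exp(-\|y\|_p^p)\big|&\le\zeta,\label{eq:mean}\\
\E\big(g(\inprod{Z,y'})-g(\inprod{Z,y})\big)^2&\le2\|y'-y\|_p^p+2\zeta.\label{eq:incr}
\end{align}
\end{lemma}
\begin{proof}
We may assume that $\zeta$ is below a small constant. Let the $Z_i$ be $2K$-wise independent copies of the variable of Lemma~\ref{lem:round} with $M=(n/\zeta)^2$, where $K=\Theta(\log(1/\zeta))$ is even. Let $Y_i=\exp(\mathbf{i}y_iZ_i)$ if $p\ge1$, and $Y_i=\exp(-y_iZ_i)$ if $p<1$. Then $|Y_i|\le1$ and $g(\inprod{Z,y})=\mathrm{Re}\prod_iY_i$. The means $\nu_i=\E Y_i$ equal $\exp(-y_i^p)\pm\Oh(1/M)$, so $\prod_i\nu_i=\exp(-\|y\|_p^p)\pm\Oh(\zeta^2)$.

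The variables $W_i=Y_i/\nu_i-1$ have mean zero and satisfy $|W_i|=\Oh(1)$ and $\sum_i\E|W_i|^2\le\sum_i(|\nu_i|^{-2}-1)=\Oh(1)$. Let $\Phi(z)=\prod_i(1+zW_i)$. Then $|\Phi(1)|=\Oh(1)$, and for \eqref{eq:mean} it suffices to prove $|\E\Phi(1)-1|\le\Oh(2^{-\Omega(K)})$.

Let $T$ be the sum of the coefficients of $\Phi$ of degree at most $K$. By $2K$-wise independence, $\E T=1$ and $\E|T|^2\le\prod_i(1+\E|W_i|^2)=\Oh(1)$. Put $A_1=|\sum_iW_i|$ and $A_2=\sum_i|W_i|^2$. The inequality $|1+w|\le\exp(\mathrm{Re}\,w+|w|^2/2)$ gives $|\Phi(z)|\le\exp(2A_1+2A_2)$ on the circle $|z|=2$. If $A_1,A_2\le K/10$, Cauchy's estimates therefore give $|\Phi(1)-T|\le\exp(0.4K)2^{-K}=2^{-\Omega(K)}$.

The $K$-th moments of $A_1$ and $A_2$ are the same as under full independence, and under full independence $\E\exp(20A_j)=\Oh(1)$ for $j=1,2$. Hence $\E A_j^K=\Oh((K/20)^K)$ and $\Pr(A_j>K/10)=\Oh(2^{-K})$. By Cauchy--Schwarz, these events contribute $\Oh(2^{-K/2})$ to $\E|\Phi(1)-T|$. This proves \eqref{eq:mean}.

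Finally, $(g(b)-g(a))^2\le2(1-g(b-a))$ holds for all $a,b$ if $g=\cos$, and for $0\le a\le b$ if $g(u)=\exp(-u)$. So \eqref{eq:incr} follows from \eqref{eq:mean} applied to $y'-y$.
\end{proof}

\subsection{Robust tracking of $\|x\|_p$}

In this subsection $\eps$ is below a small constant and $\eps^{-2}\Lambda=\Oh(n)$. We obtain accuracy $\Oh(\eps)$, which suffices after rescaling. Let $\theta_0$ be a constant power of two with $(5/8)^\rho+\theta_0^{-\rho}\le1$, and set
$$L=\lceil\rho^{-1}\log(1/\eps)\rceil,\qquad R_e=\theta_02^{L+e},\qquad \zeta=2^{-pL}37^{-L},\qquad C_0=(1-2^{-\rho})^{-1/\rho}.$$

\paragraph{Clocks and blocks.} A {\em clock} with threshold $\theta\ge\theta_0$, started at time $a$, runs a fresh copy of the tracker of Theorem~\ref{thm:bdn} on the updates after time $a$. It {\em rings} when the estimate first reaches $\theta/2$. We call it {\em correct} if its estimates are accurate until it rings or is discarded, including at that last step. Before a correct clock rings we have $\|x[a,t]\|_p\le5\theta/8$. One more update has norm at most $\theta/\theta_0$, so by \eqref{eq:norm} we have $\|x[a,t]\|_p\le\theta$ throughout the life of the clock. If it rings at time $b$, then $\|x[a,b]\|_p\ge\theta/3$.

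We divide time into {\em epochs} $(T_e,T_{e+1}]$ for $e=0,1,\ldots$, and we put $T_e=0$ for $e\le0$. Each epoch is divided into nested {\em blocks} of levels $0,\ldots,L$, the epoch itself being the block of level $0$. In epoch $e$, the current block of level $\ell$ has a clock with threshold $2^{-\ell}R_e$, started when the block starts. When some clocks ring, let $\ell$ be the least level among them. The current blocks of levels $\ell,\ldots,L$ then end, and new blocks with new clocks begin. If $\ell=0$, a new epoch begins. As long as all clocks are correct, the following hold.
\begin{enumerate}
\item[(B1)] Every block $(a,b]$ of level $\ell$ in epoch $e$, complete or not, has $\|x[a,b]\|_p\le2^{-\ell}R_e$.
\item[(B2)] A block of level $\ell-1$ contains at most $37$ blocks of level $\ell$. Indeed, all but the last have norm at least $2^{-\ell}R_e/3$, and by \eqref{eq:norm} there are at most $6^\kappa$ of those.
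\item[(B3)] We have $\|x^{(t)}\|_p\le C_0R_e$ for $t\le T_{e+1}$, by (B1) and \eqref{eq:norm}. For $e\ge1$ and $t\ge T_e$ we have $\|x^{(t)}\|_p\ge R_e/6$. In particular $e\le E$ for some $E=\Oh(\log m)$.
\end{enumerate}
Let $N_c=(E+1)37^{L+1}$, which bounds the number of clocks under (B2) and (B3). Each clock is given failure probability $\delta/(3N_c)$.

\paragraph{Estimators.} Fix $e\ge1$. For $Z$ as in Lemma~\ref{lem:feature}, define
$$\phi_j(t)=g\big(\inprod{Z,x[T_{e-j},t]}/R_e\big)\quad(0\le j\le L),\qquad \phi_{-1}(t)=1 .$$
Note that $\phi_j(0)=1$. For an interval $(a,b]$ define the following query, a function of $Z$:
$$q_{j,(a,b]}=\big(\phi_j(b)-\phi_j(a)\big)-\big(\phi_{j-1}(b)-\phi_{j-1}(a)\big).$$
For $0\le\ell,j\le L$, the {\em estimator} $(e,\ell,j)$ is an independent copy of the mechanism of Lemma~\ref{lem:fine}, whose samples are copies of $Z$. With $h=\max(\ell,j)$, its parameters are
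$$k=37^\ell,\qquad v=\Theta(2^{-ph}),\qquad B=\Theta(1),\qquad \eta=\eps2^{-ph/8},$$
and its failure probability is $\delta2^{-\ell-j}/(12E)$. If $\ell\ge1$, it is asked $q_{j,(a,b]}$ at the end of each block $(a,b]$ of level $\ell$ in epoch $e$. If $\ell=0$, it is asked only $q_{j,(0,T_e]}$, at time $T_e$.

The estimator is created at time $T_{e-j}$ and deleted at time $T_{e+1}$. For each sample it keeps the at most two inner products that define $\phi_j(t)$ and $\phi_{j-1}(t)$, together with their values at the start of the current block of level $\ell$. This lets it evaluate its queries.

\paragraph{Output.} Before time $T_1$ we store the nonzero entries of $x^{(t)}$ and compute the norm directly. Now let $T_e\le t<T_{e+1}$ with $e\ge1$. After processing update $t$, let $s_\ell$ be the start of the current block of level $\ell$, so that $T_e=s_0\le\cdots\le s_L\le t$. The interval $(0,s_L]$ is the disjoint union of $(0,T_e]$ and, for each $\ell\ge1$, the at most $37$ complete blocks of level $\ell$ that make up $(s_{\ell-1},s_\ell]$. Let $\Sigma$ be the sum, over these intervals and over all $j$, of the answers given for them. We output
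$$R_e\big(-\ln(1+\Sigma)\big)^{1/p}.$$
The algorithm stops and fails if this is undefined, or if it would exceed one of the size bounds that we derive for correct clocks. Thus its space bound always holds.

\begin{lemma}\label{lem:correct}
Against any adaptive adversary, with probability at least $1-2\delta/3$ all outputs are $(1\pm\Oh(\eps))\|x^{(t)}\|_p$.
\end{lemma}
\begin{proof}
The clocks are handled by the sketch switching argument of \cite{BJWY22}. Number them in order of creation, and fix all coins except those of clock $i$. This clock affects the execution only by ringing. So the stream it reads is a prefix of the stream it would read if it were silenced, and that stream is fixed. Hence it is incorrect with probability at most $\delta/(3N_c)$. If the first $N_c$ clocks are correct, no others are created. All clocks are therefore correct with probability at least $1-\delta/3$.

Next fix an estimator $(e,\ell,j)$. Regard the adversary and the rest of the algorithm as one analyst, who stops asking as soon as some clock is incorrect. This analyst learns about the estimator only through its answers. We check the assumptions of Lemma~\ref{lem:fine} for its queries $q=q_{j,(a,b]}$. Here expectations are over a fresh $Z$, with the stream fixed.

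We always have $|q|\le4$. If $\ell\ge1$, apply \eqref{eq:incr} and (B1) to $\phi_j(b)-\phi_j(a)$ and to $\phi_{j-1}(b)-\phi_{j-1}(a)$. This gives $\E q^2=\Oh(2^{-p\ell})$. If $j\ge1$, apply \eqref{eq:incr} instead to $\phi_j(t)-\phi_{j-1}(t)$ for $t=a,b$. The two frequency vectors differ by $0$ or by $x[T_{e-j},T_{e-j+1}]$, which has norm at most $2^{-j}R_e$. This gives $\E q^2=\Oh(2^{-pj})$. In all cases $\Var(q)=\Oh(2^{-ph})$.

It remains to bound the total variance when $\ell\ge1$. Let $j'\in\{j,j-1\}$, and sum over the blocks $(a,b]$ of level $\ell$. If $p\ge1$, then \eqref{eq:incr}, \eqref{eq:norm} and (B1) give
$$\sum\E\big(\phi_{j'}(b)-\phi_{j'}(a)\big)^2\le2\sum\|x[a,b]\|_p^p/R_e^p+2\cdot37^\ell\zeta\le4 .$$
If $p<1$, then $\phi_{j'}$ is nonincreasing in time with values in $[0,1]$, so the left side is at most $1$. Thus $\sum\Var(q)=\Oh(1)$. By Lemma~\ref{lem:fine} and a union bound, all estimators with $e\le E$ are accurate except with probability $\delta/3$.

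Suppose that all clocks and estimators succeed. The errors in $\Sigma$ add up to at most $37\eps\sum_{h\ge0}(2h+1)2^{-ph/8}=\Oh(\eps)$. The queries in $\Sigma$ telescope in time and in $j$, and their sum is $\phi_L(s_L)-1$. By \eqref{eq:mean},
$$1+\Sigma=\exp\big(-\|x[T_{e-L},s_L]\|_p^p/R_e^p\big)\pm\Oh(\eps).$$
The vector $x^{(t)}-x[T_{e-L},s_L]=x^{(T_{e-L})}+x[s_L,t]$ has norm $\Oh(2^{-L}R_e)$ by (B1) and (B3). Since $2^{-\rho L}\le\eps$ and $\|x^{(t)}\|_p=\Theta(R_e)$, inequality \eqref{eq:norm} gives $\|x[T_{e-L},s_L]\|_p=(1\pm\Oh(\eps))\|x^{(t)}\|_p$. The exponential above is bounded away from $0$ and $1$, so inverting it gives relative error $\Oh(\eps)$.

In the implementation we evaluate $g$ to within $\zeta$, keeping its values in $[-1,1]$. This changes the mean and the standard deviation of each query by at most $4\zeta$, which affects none of the bounds above.
\end{proof}

\begin{lemma}\label{lem:space}
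The algorithm uses $\Oh(\eps^{-2}\Lambda)$ words of $\Oh(\log(nm))$ bits.
\end{lemma}
\begin{proof}
For estimator $(e,\ell,j)$ we have $D=\Oh(2^{ph/2}(h+1)\Lambda)$, $v/\eta^2=\Oh(2^{-3ph/4}\eps^{-2})$ and $\log(1/\eta)=\Oh(L)$. Each sample needs $\Oh(1)$ words for its inner products. A seed for $Z$ has $\Oh(L)$ words. The seeds in a group need only be pairwise independent, so they can be taken as the values of a random affine function, described by $\Oh(L)$ words for the whole group. The estimator therefore uses
$$\Oh\Big((h+1)\Lambda\big(2^{-ph/4}\eps^{-2}+2^{ph/2}L^3\big)\Big)$$
words. For each pair $(\ell,j)$ at most $j+1$ estimators are alive at once, and $2h+1$ pairs have a given value of $h$. As $2^{pL}=\Oh(\eps^{-\kappa})$, the total is
\begin{equation}\label{eq:space}
\Oh\Big(\Lambda\eps^{-2}\sum_{h\ge0}(h+1)^32^{-ph/4}+\Lambda\eps^{-\kappa/2}L^6\Big)=\Oh(\eps^{-2}\Lambda).
\end{equation}
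The $L+1$ live clocks use $\Oh(L(L+\Lambda))$ words, and the answers needed for $\Sigma$ use $\Oh(L^2)$ words. In epoch $0$ the integer vector $x^{(t)}$ has at most $\|x^{(t)}\|_p^p\le R_0^p=\Oh(\eps^{-\kappa})$ nonzero entries.
\end{proof}

Subsampling the stream now removes $m$ from the word size.

\begin{theorem}\label{thm:upper}
Let $p\in(0,2]$ and $\eps^{-2}\Lambda\le n$. There is an insertion-only streaming algorithm that provides robust tracking of $\|x\|_p$ with accuracy $\eps$ and failure probability $\delta$, using
$$\Oh\big(\eps^{-2}\log n\cdot(\log\log m+\log(1/\delta))\big)$$
bits of memory.
\end{theorem}
\begin{proof}
Let $M=n^C$ for a large constant $C$. If $m\le M$, Lemmas~\ref{lem:correct} and~\ref{lem:space} suffice. Otherwise we put a filter in front of the algorithm. The filter works in stages $s=0,1,\ldots$. In stage $s$ it forwards each update with probability $2^{-s}$ and gives it weight $2^s$. The stage ends when $M$ updates have been forwarded. Let $\tilde x$ be the current weighted frequency vector.

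The filter's coins are fresh, so the following bounds hold against an adaptive adversary. Stage $s$ lasts for more than $2M2^s$ arrivals with probability at most $\exp(-M/4)$. Up to that many arrivals, for each $i\in[n]$, the number of forwarded copies of $i$ in the stage minus $2^{-s}$ times the number of its arrivals is a martingale. Its increments are at most $1$ in absolute value, and its total conditional variance is at most $2M$. By Freedman's maximal inequality \cite{Fre75}, it stays within $\pm M^{2/3}$ except with probability $2\exp(-\Omega(M^{1/3}))$. On these events a complete stage has at least $2^s$ arrivals, so there are at most $\log m+2$ stages. Since $\Lambda\le n$, all these events hold with probability at least $1-\delta/3$.

In stage $0$ we have $\tilde x=x$. In stage $s\ge1$ we have $\|\tilde x-x\|_\infty\le2^{s+1}M^{2/3}$ on the events above, while always
\begin{equation}\label{eq:stage}
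M2^{s-1}/n\le\|\tilde x\|_p\le n^{1/p}M2^{s+1}.
\end{equation}
(The upper bound also holds for $s=0$.) For large $C$ this gives $\|\tilde x-x\|_p\le\eps^{1/\rho}\|\tilde x\|_p$. By \eqref{eq:norm} it is enough to track $\|\tilde x\|_p$.

We run the algorithm on the forwarded stream, treating a weighted update as one step. The analysis of the clocks requires each update to have norm at most $\theta/\theta_0$, which in epoch $e$ is implied by $s\le e$. This holds by induction on time: just before an update with $s\ge1$, (B3) and \eqref{eq:stage} give $M2^{s-1}/n\le C_0\theta_02^{L+e}$, and $2^L\le\poly(n)$. So Lemma~\ref{lem:correct} applies unchanged.

The other halves of (B3) and \eqref{eq:stage} give $s\ge e-\Oh(\log n)$. Hence all weights in epochs $e-L,\ldots,e$ are multiples of a known power of two $u$ with $u\ge2^e/\poly(n)$. Their sum is at most $nC_0R_e\le\poly(n)\,u$. In units of $u$, every clock and every estimator thus reads a stream of length $\poly(n)$. (A clock expands a weighted update into unit updates and inspects its estimate after the last one.) Words of $\Oh(\log n)$ bits therefore suffice. The current values of $s$ and $e$ are stored once, in $\Oh(\log\log m)$ bits, and the output is a floating-point number.
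\end{proof}

For $p<1$ the inner products can be replaced by single bits, using the Laplace transform idea of Cohen \cite{Coh17}.

\begin{corollary}\label{cor:small}
If $p<1$, $m\le\poly(n)$ and $\eps^{-2}\Lambda\le n$, then $\Oh(\Lambda(\eps^{-2}+\eps^{-1}\log n))$ bits suffice for robust tracking of $\|x\|_p$.
\end{corollary}
\begin{proof}
Let a sample consist of $Z$ together with independent random strings $U_1,\ldots,U_m$ of $\Oh(\log n)$ bits. Use $U_t$ to let update $t$ {\em fire} with probability $1-\exp(-Z_{a_t}/R_e)$, up to error $\zeta/m$. Redefine $\phi_j(t)$ as the indicator that no update in $(T_{e-j},t]$ fires. Given $Z$, its mean is within $\zeta$ of the old value. Two such indicators for nested intervals differ only if an update in the difference of the intervals fires. So \eqref{eq:mean} and \eqref{eq:incr} hold for them with $2\zeta$ in place of $\zeta$. They are also monotone in time, so the proof of Lemma~\ref{lem:correct} applies.

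The string $U_t$ is drawn at time $t$ and is never needed again, so each sample keeps $\Oh(1)$ bits. The first term of \eqref{eq:space} now counts bits. Everything else takes $\Oh(\eps^{-1}\Lambda)$ words, since $\kappa=1$.
\end{proof}

\subsection{A lower bound for strong tracking of $\|x\|_2$}

Fix $0<c<1/2$. Let $N$ be a power of $4$ that is large in terms of $c$. Let $\alpha\le1$ be a power of $2$, and let $\beta=2^{-K}$, where
\begin{equation}\label{eq:range}
K\ge10,\qquad K/\alpha\le N^{1/2-c}.
\end{equation}
Let $W$ be the set of powers of two in $[\sqrt N/\alpha,\ N^{(1+c)/2}/\alpha]$. Then $|W|\ge\frac c2\log N$, and $N/w\ge KN^{c/2}$ for all $w\in W$. For $w\in W$ define the positive integers
$$d=\alpha^2w^2/N,\qquad k=N/(\alpha w),\qquad b=N/(2w)-1 .$$
They satisfy $d\mid w$, $k^2d=N$, $kd=\alpha w$ and $N/(4w)\le b\le k$.

We define a distribution $\mathcal H$ on streams over $[N]$ of length at most $2N$. The repeated word in step 3 is from \cite{BZ25}. The use of an item common to a constant fraction of the blocks, to gain a factor $\log(1/\beta)$, is from \cite{KPW21,SWZ26}.
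\begin{enumerate}
\item Draw a uniform $w\in W$. Then draw, uniformly and independently, an offset $o\in\{0,\ldots,2w-1\}$, a bit $\sigma$, a sequence $X\in[N]^N$ and a word $y\in[N]^d$.
\item Let $t_i=o+2wi$. For $i\in[b]$, block $i$ consists of the positions $(t_{i-1},t_i]$ of $X$. Divide the first half of each block into $w/d$ {\em slots} of length $d$. If $\sigma=1$, then independently for each block, with probability $1/2$, overwrite a uniformly random slot with $y$.
\item The stream is the resulting sequence, followed by $k$ copies of $y$.
\end{enumerate}
Let $F$ be the squared $\ell_2$ norm of the frequency vector of this stream.

\begin{lemma}\label{lem:gap}
We have $\E F\le20N$. Moreover, conditionally on any $w$ and $o$,
$$\Pr(F\le3N+\alpha N/50\mid\sigma=0)\ge0.9,\qquad\Pr(F\ge3N+\alpha N/10\mid\sigma=1)\ge1-\beta .$$
\end{lemma}
\begin{proof}
Let $z$ and $u$ be the frequency vectors of $X$ and $y$. Then $\E\|z\|_2^2=2N-1$, $\|u\|_2^2\ge d$ and $\E\|u\|_2^2\le d+d^2/N$. The frequency vector of the stream is coordinatewise at most $z+2ku$. So $\E F\le4N+16N$.

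If $\sigma=0$, then $F=\|z\|_2^2+N+2k\inprod{z,u}+k^2(\|u\|_2^2-d)$. The indicators of collisions between pairs of positions of $X$ are pairwise independent, so $\|z\|_2^2$ has variance at most $2N$. The last two terms are nonnegative, and their total mean is at most $3\alpha w$. Both $\sqrt N$ and $\alpha w$ are at most $\alpha N^{1-c/2}$. The first bound follows from the inequalities of Chebyshev and Markov.

If $\sigma=1$, put $h=\log N$ and $\Psi(z)=\sum_iz_i\min(z_i,h)\le\|z\|_2^2$. Since $\Pr(z_i=f)\le1/f!$, we have $\E\Psi(z)\ge2N-2$. Changing or deleting one item changes $\Psi$ by at most $2h$. By McDiarmid's inequality and \eqref{eq:range}, we have $\Psi(z)\ge2N-\alpha N/100$ except with probability $\exp(-\Omega(\alpha^2N/h^2))\le\beta/2$. The number $s$ of overwritten slots is at least $b/4$, except with probability $\exp(-b/8)\le\beta/2$.

Overwriting deletes at most $bd\le\alpha w/2$ items of $X$. The frequency vector $z'$ of the remaining items therefore has $\Psi(z')\ge\Psi(z)-h\alpha w\ge\Psi(z)-\alpha N/100$. Outside the two exceptional events,
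$$F=\|z'+(k+s)u\|_2^2\ge\Psi(z')+k^2d+2skd\ge2N-\frac{\alpha N}{50}+N+\frac{\alpha N}8\ge3N+\frac{\alpha N}{10}.\qedhere$$
\end{proof}

The next lemma is the distributional form of the theorem of \cite{SWZ26} that our reduction needs.

\begin{lemma}\label{lem:oneshot}
Suppose a deterministic streaming algorithm with $S$ bits of memory outputs a number $Y$ such that $|Y-F|\le\alpha(F+N)/1000$ with probability at least $1-\beta$ under $\mathcal H$. Then $S\ge K|W|/(4\alpha^2)$.
\end{lemma}
\begin{proof}
Let $M_t$ be the memory state after $t$ items. All entropies and informations below refer to the run on the unmodified sequence $X$, whose law does not depend on $w$ or $o$. For $2w\le t\le N$ define
$$I_w(t)=I\big(X_{(t-2w,\,t-w]};M_t\mid M_{t-2w}\big)=H(M_t\mid M_{t-2w})-H(M_t\mid M_{t-w}).$$
The equality holds because the items are independent. Put $I_w(t)=0$ for $t<2w$. The elements of $W$ are consecutive powers of two, so the sum over $w$ telescopes:
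\begin{equation}\label{eq:telescope}
\sum_{w\in W}I_w(t)\le S\qquad\text{for every }t\le N.
\end{equation}

Call $(w,o)$ {\em good} if the error probability given $(w,o)$ is at most $2\beta$. The random pair $(w,o)$ is good with probability at least $1/2$. Fix a good pair. The error probability given either value of $\sigma$ is at most $4\beta$. By Lemma~\ref{lem:gap}, the event $Y<3N+\alpha N/20$ has probability at least $1/2$ if $\sigma=0$, and at most $5\beta$ if $\sigma=1$.

Let $P$ and $Q$ be the laws of $(y,M_{t_0},\ldots,M_{t_b})$ for $\sigma=0$ and $\sigma=1$. In both cases $Y$ is obtained from this tuple by the same random map. So data processing and Lemma~\ref{lem:kl} give
$$\KL{P}{Q}\ge\tfrac12\log\tfrac1{5\beta}-1\ge K/4 .$$

Given $y$, the states form a Markov chain under both laws, with the same initial distribution. Let $P_i$ be the law of the state after block $i$, given the state before it, when the block is uniform. Let $P_i^y$ be that law when a random slot of the block is overwritten with $y$. The $i$-th transition is $P_i$ under $P$, and it is $(P_i+P_i^y)/2$ under $Q$. The chain rule and Lemma~\ref{lem:kl} give
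$$\KL{P}{Q}=\sum_{i=1}^b\E\KL{P_i}{\tfrac{P_i+P_i^y}2}\le\sum_{i=1}^b\E\KL{P_i^y}{P_i}.$$
The expectations are under $P$, where $y$ is uniform and independent of $M_{t_{i-1}}$. Overwriting a slot $J$ with $y$ has the same effect as conditioning on $X_J=y$. By convexity of relative entropy, and then because the slots are independent given $M_{t_{i-1}}$,
$$\E\KL{P_i^y}{P_i}\le\frac dw\sum_{J}I(X_J;M_{t_i}\mid M_{t_{i-1}})\le\frac dw\,I_w(t_i).$$
Every good pair therefore satisfies
$$\sum_{i=1}^bI_w(o+2wi)\ge\frac{Kw}{4d}=\frac{KN}{4\alpha^2w}.$$

Let $\gamma_w$ be the fraction of the $2w$ offsets that are good for $w$, so that $\sum_w\gamma_w\ge|W|/2$. Different offsets involve disjoint sets of times. Hence $\sum_{t\le N}I_w(t)\ge\gamma_wKN/(2\alpha^2)$. Summing over $w$ and using \eqref{eq:telescope} gives $NS\ge|W|KN/(4\alpha^2)$.
\end{proof}

\begin{theorem}\label{thm:lower}
Fix $0<c<1/2$ and let $n$ be sufficiently large. Suppose that $n\le m\le2^n$, $\eps\le2^{-18}$, $\delta\le1/3$ and $\Lambda/\eps\le n^{1/2-c}$. Every algorithm that provides strong tracking of $\|x\|_2$ in insertion-only streams, with accuracy $\eps$ and failure probability $\delta$, uses
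$$\Omega_c\big(\eps^{-2}\log n\cdot(\log\log m+\log(1/\delta))\big)$$
bits of memory. Consequently, strong tracking and robust tracking of $\|x\|_2$ both have space complexity $\Theta_c(\eps^{-2}\Lambda\log n)$ in this range.
\end{theorem}
\begin{proof}
Let $N$ be the largest power of $4$ not exceeding $n^{1-c/2}$, and let $\alpha$ be the power of two in $[2^{17}\eps,2^{18}\eps)$. Put
$$J=\big\lfloor\min\big(n^{c/2},\tfrac c4\log m\big)\big\rfloor,\qquad\beta=2\delta/J .$$
Since $\log\log m\le\log n$, the number $K=\log(1/\beta)$ satisfies $\Omega_c(\Lambda)\le K\le\Lambda$. For large $n$, condition \eqref{eq:range} holds with $c/2$ in place of $c$. Let $\mathcal H$ be the corresponding distribution.

Form a random stream with $J$ phases. Phase $j$ is an independent sample from $\mathcal H$ on its own copy of $[N]$, with each item repeated $2^j$ times in a row. The universe has size $JN\le n$. The length is at most $2^{J+2}N\le m$, and we pad it to $m$ arbitrarily. Fix the algorithm's random string so that it fails on this random stream with probability at most $\delta$.

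Let $V_j$ be the squared norm after the first $j-1$ phases. Lemma~\ref{lem:gap} gives $\E V_j\le7\cdot4^jN$. Let $G_j$ be the event that $V_j\le42\cdot4^jN$ and that all outputs in the first $j-1$ phases are correct. Then $\Pr(G_j)\ge1-\frac16-\frac13=\frac12$. The events ``$G_j$ holds and some output in phase $j$ is wrong'' are disjoint for different $j$, and their total probability is at most $\delta$. So for some $j$, the probability of an error in phase $j$ given $G_j$ is at most $2\delta/J=\beta$.

The event $G_j$ depends only on the first $j-1$ phases. Fix an outcome of these phases in $G_j$ for which the conditional error probability is still at most $\beta$. This fixes $V_j$ and the memory state at the start of phase $j$.

We obtain a deterministic algorithm for $\mathcal H$ with the same memory. It starts from that state, feeds each input item to the tracker $2^j$ times, and turns the last estimate $\tilde f$ into $Y=4^{-j}(\tilde f^2-V_j)$. The true squared norm is $V_j+4^jF$. So with probability at least $1-\beta$,
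$$|Y-F|\le3\eps(42N+F)\le\alpha(F+N)/1000 .$$
By Lemma~\ref{lem:oneshot} the memory is at least $K|W|/(4\alpha^2)=\Omega_c(\eps^{-2}\Lambda\log n)$ bits.

Robust tracking implies strong tracking, and our assumptions give $\eps^{-2}\Lambda\le n$. The last statement therefore follows from Theorem~\ref{thm:upper}.
\end{proof}

\end{document}
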